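\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm,fullpage,hyperref}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Localization without positivity for products of local random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study i.i.d.\ products of finite-range random operators on $\ell^2(\bbZ^d;\bbC^q)$ whose entries have arbitrary signs or phases. Simulations have long indicated that the leading Lyapunov vector of such a product is localized. Under an irreducibility condition, we prove this for $d=1$ and $d=2$, uniformly in the system size, unless the normalized products have bounded entries. In every dimension, when the second moment is dominated by the noise and we are outside the $L^2$ region, we show that there is no intermediate phase. Either the norm grows at exactly its mean-square rate and the vector spreads out, or the growth rate is strictly smaller and the vector localizes. The results apply to coupled map lattices with random multipliers, to transfer matrices of the Anderson model and to monitored quantum walks.
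\end{abstract}

\maketitle

\section{Introduction}

Fix $d,q\ge1$ and an i.i.d.\ field $\omega=(\omega_{n,x})_{n\ge1,x\in\bbZ^d}$. Set $\cF_n\coloneqq\sigma(\omega_{t,x}\colon t\le n)$. The symbol $|\cdot|$ denotes the sup-norm for sites and the Euclidean (Hilbert--Schmidt) norm for elements of $\bbC^q$ and for $q\times q$ matrices. We write $B(x,\rho)$ for the set of sites within distance $\rho$ of $x$, and $P_B$ for multiplication by $\ind_B$.

We consider random operators $A_n$ on $\ell^2(\bbZ^d;\bbC^q)$ given by a \textit{local rule} of range $R\ge 1$. This means that the $q\times q$ blocks $A_n(x,y)$ vanish for $|x-y|>R$, and are otherwise of the form
\[
A_n(x,y)=F_{x-y}\big((\omega_{n,y+z})_{|z|\le R}\big).
\]
The same rule defines operators on the torus $(\bbZ/L\bbZ)^d$ when $L$ is large. Throughout the paper we assume that, on $\bbZ^d$ and on all large tori, almost surely
\begin{equation}\label{bounded}
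C^{-1}\|\psi\|\le\|A_n\psi\|\le C\|\psi\|\quad\text{for all }\psi .
\end{equation}
Given a finitely supported $\psi_0\ne0$, we set
\[
M_n\coloneqq A_n\cdots A_1,\qquad \psi_n\coloneqq M_n\psi_0,\qquad I_n\coloneqq\frac{\sum_x|\psi_n(x)|^4}{\|\psi_n\|^4}.
\]
The \textit{inverse participation ratio} $I_n$ is bounded away from zero precisely when one site carries a positive fraction of the mass. On a torus, the direction of $\psi_n$ is a Markov chain on projective space, and the law of the \textit{leading Lyapunov vector} is stationary for this chain.

\smallskip

Second moments are governed by the map $\Phi(Y)\coloneqq\bbE[A_1^*YA_1]$. With $\bar A\coloneqq\bbE[A_1]$, we define
\[
\Phi_0(Y)\coloneqq\bar A^*Y\bar A,\qquad r\coloneqq\lim_{n\to\infty}\|\Phi^n(I)\|^{1/n},\qquad \bar r\coloneqq\lim_{n\to\infty}\|\bar A^n\|^{2/n}\le r .
\]
Thus $r$ is the mean-square growth rate. Let $\cS$ be the space of self-adjoint convolution operators with continuous symbol. For $Y\in\cS$, let $\tr Y$ be the trace of the block $Y(0,0)$. We use two conditions.
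\begin{itemize}
\item[(S)] There exist $m\ge1$ and $c_0>0$ such that $(\Phi^m-\Phi_0^m)(Y)\ge c_0(\tr Y)I$ for all $Y\in\cS$ with $Y\ge0$.
\item[(G)] We have $r>\bar r$.
\end{itemize}
Condition (S) is an irreducibility assumption: in $m$ steps, the noise scatters every Fourier mode into every other one. Condition (G) says that fluctuations, rather than the mean, dominate the second moment. It follows from (S) when $d\le2$, and it is trivial when $\bar A=0$. Under (S) and (G), there is $X\in\cS$ with $cI\le X\le CI$ and $\Phi(X)=rX$ (Lemma~\ref{second}). Hence
\[
W_n\coloneqq r^{-n}\langle\psi_n,X\psi_n\rangle
\]
is a positive martingale, comparable to $r^{-n}\|\psi_n\|^2$. Finally, with $N_n\coloneqq\sum_y|M_n(y,0)|^2$, we set
\[
\gamma(s)\coloneqq\limsup_{n\to\infty}\frac1n\log\bbE\big[(r^{-n}N_n)^s\big],\qquad p^*\coloneqq\sup\{s\ge1\colon\gamma(s)=0\}.
\]
The function $\gamma$ is finite and convex on $(0,\infty)$. It vanishes on $[1,p^*]$ and is positive on $(p^*,\infty)$. We call the set of models with $\gamma(2)=0$ the \textit{$L^2$ region}.

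\smallskip

Products of this type are the usual model for the tangent dynamics of spatially extended chaotic systems. Localization of their leading Lyapunov vector was observed numerically in \cite{K86,GP91}. Pikovsky and Politi \cite{PP98} explained it heuristically by comparing $\log|\psi_n|$ with a KPZ interface. The phenomenon has since been reported for Hamiltonian lattices \cite{PP01}, and the interface picture has been tested in two dimensions \cite{PLP13}. We refer to \cite{PP16} for an overview.

The mathematical theory concerns \textit{nonnegative} entries, for which $M_n$ is the transfer matrix of a directed polymer \cite{EW89}. There, localization is tied to the decay of the normalized partition function \cite{CH02,CSY03,CH06}; see \cite{Y08,Y10} for general nonnegative matrices. For polymers the decay is exponential at every temperature when $d=1$ \cite{CV06} and $d=2$ \cite{L10}. For $d\ge3$, Junk and Lacoin \cite{JL24,JL25} proved that the partition function cannot vanish subexponentially, and their argument has been adapted to a continuous setting in \cite{HXX26}.

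These proofs use positivity. The size-biased environment is described by a random path, and lower bounds are obtained by discarding paths. Neither is available when paths interfere, which is the typical situation for derivatives of chaotic maps, for symplectic matrices and for quantum amplitudes. Complex weights were analyzed on trees in \cite{DES93}, and a localization transition for a monitored quantum particle was predicted in \cite{JM24}. We do not know of a published proof of localization on the lattice which allows cancellations.

\section{Results}

We say that the model is \textit{localized} if there exist $c>0$ and $L_0$ with the following property. On $\bbZ^d$ and on every torus of side $L\ge L_0$, for every finitely supported $\psi_0\neq0$, almost surely
\begin{equation}\label{localized}
\limsup_{n\to\infty}\frac1n\log\|\psi_n\|\le\frac12\log r-c\qquad\text{and}\qquad\liminf_{n\to\infty}\frac1n\sum_{t<n}I_t\ge c .
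\end{equation}
By Fatou's lemma, the inverse participation ratio then has mean at least $c$ under every stationary law on every such torus. So with probability at least $c/2$, the leading Lyapunov vector puts a fraction at least $c/2$ of its mass on a single site, however large $L$ is.

\subsection{Localization in dimensions one and two}

One obstruction has to be excluded: if $A_n$ is a multiple of a unitary operator, the first inequality in \eqref{localized} fails. We call the model \textit{rigid} if the entries of $r^{-n/2}M_n$ are almost surely bounded by a constant which does not depend on $n$.

\begin{theorem}\label{low}
Let $d\in\{1,2\}$ and assume \textup{(S)}. If the model is not rigid, then it is localized.
\end{theorem}

The noise may be arbitrarily weak, and its law may be discrete.

\subsection{Absence of an intermediate phase}

In higher dimension, a delocalized phase is expected at weak noise. Our second result shows that only two behaviors are possible outside the $L^2$ region.

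\begin{theorem}\label{sharp}
Let $d\ge1$ and assume \textup{(S)}, \textup{(G)} and $\gamma(2)>0$. Then exactly one of the following holds.
\begin{itemize}
\item[(a)] We have $p^*=1$, and the model is localized.
\item[(b)] We have $p^*\in[1+\frac2d,2)$. On $\bbZ^d$, for every finitely supported $\psi_0\ne0$, almost surely $\lim_nW_n>0$ and $\sum_nI_n<\infty$. Moreover $\bbP(\sup_nW_n\ge u)\le Cu^{-p^*}$, where $C$ depends on $\psi_0$.
\end{itemize}
In particular, if $W_n\to0$ with positive probability, then $W_n\to0$ exponentially fast almost surely.
\end{theorem}

\begin{corollary}\label{open}
Consider a family of models satisfying \textup{(S)} and \textup{(G)}, whose local rule depends continuously on a parameter, uniformly in $\omega$. The set of parameters for which $p^*=1$ is open. At any point of its boundary where $\gamma(2)>0$, alternative \textup{(b)} holds.
\end{corollary}

\begin{remark}
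For directed polymers, the corresponding dichotomy is that of \cite{JL24,JL25}, and the bound $p^*\ge1+2/d$ is due to Junk \cite{J22}. The assumption $\gamma(2)>0$ plays the role of the condition $\beta>\beta_2$ in \cite{JL25}. For $d\ge3$ we do not study the $L^2$ region, and we do not determine whether a given family loses localization on its boundary or outside it. Our proofs also require independence in time, so they do not cover deterministic chaotic dynamics.
\end{remark}

\subsection{Three examples}\label{examples}

In these examples the random variables are bounded, nonconstant, and i.i.d.\ in space and time. The multipliers $a$ are also bounded away from zero.

\smallskip

\noindent(1) \textit{Coupled map lattices.} Let $q=1$ and $A_n=Da_n$. Here $a_n$ is multiplication by real or complex variables, and $D$ is a finite-range convolution whose symbol does not vanish.

\smallskip

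\noindent(2) \textit{Hamiltonian lattices.} Let $q=2$ and let $A_n$ be the map $(u_n,u_{n-1})\mapsto(u_{n+1},u_n)$ given by $u_{n+1}=(h+V_n)u_n-u_{n-1}$. Here $h$ is a self-adjoint finite-range convolution and $V_n$ is a real potential. This is a discrete wave equation in a time-dependent medium. It also includes the transfer matrices of the Anderson model on $\bbZ^{d+1}$, at every real energy.

\smallskip

\noindent(3) \textit{Monitored quantum walks.} Let $A_n=Ua_n$, where $U$ is a unitary finite-range convolution such that the matrix $(\sum_z|U(z,0)_{ij}|^2)_{i,j}$ is primitive. Each $a_{n,x}$ is diagonal, with i.i.d.\ positive entries of second moment one.

\begin{proposition}\label{check}
All three models satisfy \textup{(S)}. For $d\le2$, they are localized in the following cases:
\begin{itemize}
\item model \textup{(1)}, unless $A_n$ is a deterministic multiple of a unitary operator;
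\item model \textup{(2)}, whenever the law of the potential has at least three points in its support;
\item model \textup{(3)}, always.
\end{itemize}
In every dimension, \textup{(G)} holds for model \textup{(3)}, and for model \textup{(1)} if $\bbE[a]=0$.
\end{proposition}

In model (3), the physical law of the measurement record is $(W_n/W_0)\bbP$. Localization holds under this law too (Remark~\ref{born}).

\subsection{Organization of the paper}

Section~\ref{tools} collects the basic estimates. The main one is Lemma~\ref{nocancel}, which replaces positivity: it bounds the cost of cancellations at a junction by a constant. In Section~\ref{orga} we reduce the theorems to three propositions, which are proved in Sections~\ref{secone}, \ref{sectwo} and~\ref{secthree}. Appendix~\ref{appsecond} contains the spectral analysis of $\Phi$, and Appendix~\ref{appex} treats the examples.

\section{Preliminary estimates}\label{tools}

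We assume (S) from now on. Dividing $A_n$ by $\sqrt r$, we also assume that $r=1$. Unless stated otherwise, vectors are finitely supported, and the constants $c,C>0$ depend only on the model and on the exponents under consideration. A \textit{column} is a family $(\omega_{t,e})_{t}$ for a fixed site $e$.

\subsection{Second moments}

\begin{lemma}\label{second}
If $d\le2$, then \textup{(G)} holds. In any dimension, \textup{(G)} implies the following.
\begin{itemize}
\item[(i)] There is $X\in\cS$ with $\Phi(X)=X$ and $cI\le X\le CI$. Consequently, $c\|\psi\|^2\le\bbE\|M_n\psi\|^2\le C\|\psi\|^2$ for all $n$ and $\psi$.
\item[(ii)] If $Z=X$, or $Z=\Phi^k(P_B)$ with $k\ge0$ and $B\subset\bbZ^d$, then $|Z(x,y)|\le Ce^{-c|x-y|}$.
\item[(iii)] There is $v\in\bbR^d$ such that, for $n$ large, $K\ge1$ and $\psi$ supported in $B(0,\sqrt n)$,
\[
\bbE\big\|(I-P_{B(nv,K\sqrt n)})M_n\psi\big\|^2\le Ce^{-K}\|\psi\|^2 .
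\]
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{appsecond}. Condition (G) is in force in the rest of the main text. On a torus, we define $W_n$ using the periodization $X_L$ of the kernel of $X$. The symbol of $X_L$ is a restriction of that of $X$, so $cI\le X_L\le CI$.

\begin{lemma}\label{increments}
On $\bbZ^d$ and on large tori, the ratio $\Lambda_n\coloneqq W_{n+1}/W_n$ satisfies
\[
c\le\Lambda_n\le C,\qquad\big|\bbE[\Lambda_n\mid\cF_n]-1\big|\le\varepsilon_L,\qquad\Var(\Lambda_n\mid\cF_n)\le CI_n ,
\]
where $\varepsilon_L\to0$ as $L\to\infty$, and $\varepsilon_L=0$ on $\bbZ^d$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{bounded}. For the second, note that $\Phi_0$ commutes with periodization. Moreover $(\Phi-\Phi_0)(Y)$ has range $2R$ and depends only on the blocks $Y(z,0)$ with $|z|\le4R$. These blocks of $X_L$ converge to those of $X$.

For the variance, resample $\omega_{1,e}$. This changes $A_1\psi$ by a vector supported in $B(e,2R)$, of norm at most $C\|P_{B(e,R)}\psi\|$. By Lemma~\ref{second}(ii), $\langle A_1\psi,XA_1\psi\rangle$ changes by at most $C(\sum_xe^{-c|x-e|}|\psi(x)|)^2$. The Efron--Stein and Young inequalities bound its variance by $C\sum_x|\psi(x)|^4$. The same computation applies to $X_L$.
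\end{proof}

\subsection{A bound on cancellations}

Suppose that $\psi$ is large at $x$, and that a later stretch of the dynamics amplifies whatever it finds at the origin. We want to multiply the two gains. This is possible if we insert $m$ steps between them and translate the later stretch at random.

\begin{lemma}\label{nocancel}
There exist $b,c_1>0$ with the following property. Let $\pi$ be the probability on $\bbZ^d$ proportional to $e^{-2|z|/b}$. For every finitely supported $H\colon\bbZ^d\to\bbC^{q\times q}$, every $\psi$, every site $x$ and every $s\ge1$,
\begin{equation}\label{key}
\sum_z\pi(z)\,\bbE\Big|\sum_yH(y)\,(M_m\psi)(x+z+y)\Big|^{2s}\ge\big(c_1|H(0)|^2|\psi(x)|^2\big)^s .
\end{equation}
\end{lemma}

\begin{proof}
By Jensen's inequality and translation invariance we may take $s=1$ and $x=0$. Let $\theta_z\varphi\coloneqq\varphi(\cdot-z)$. Treating each row of $H$ separately, it suffices to prove that
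\begin{equation}\label{keyvar}
\sum_ze^{-2|z|/b}\Var\langle\theta_z\varphi,M_m\psi\rangle\ge c|\varphi(0)|^2|\psi(0)|^2\qquad\text{for all }\varphi,\psi .
\end{equation}
Apply (S) to $Y=\sum_z\theta_z\varphi\,\langle\theta_z\varphi,\cdot\rangle$, for which $\tr Y=\|\varphi\|^2$. This gives
\begin{equation}\label{global}
\sum_z\Var\langle\theta_z\varphi,M_m\psi\rangle\ge c_0\|\varphi\|^2\|\psi\|^2 .
\end{equation}
We now localize this inequality. Reveal the columns in a fixed order, and let $D_e$ be the martingale increment of $M_m$ at column $e$. Then $\|D_e\|\le C$, the kernel of $D_e$ is supported in $B_e\times B_e$ with $B_e\coloneqq B(e,2Rm)$, and
\[
\Var\langle\varphi,M_m\psi\rangle=\sum_e\bbE|\langle\varphi,D_e\psi\rangle|^2 .
\]
Set $w(x)\coloneqq e^{-|x|/b}$ with $b\ge1$. On $B_e$ we have $w=(1+O(1/b))w(e)$, and similarly for $\theta_zw$. Since $w(e-z)w(e)\le e^{-|z|/b}$, we get
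\[
|\langle\theta_z(w\varphi),D_e(w\psi)\rangle|\le e^{-|z|/b}|\langle\theta_z\varphi,D_e\psi\rangle|+\frac Cb\,\|P_{B_e}\theta_z(w\varphi)\|\,\|P_{B_e}(w\psi)\| .
\]
Square, take expectations, sum over $e$ and $z$, and apply \eqref{global} to $w\varphi$ and $w\psi$. The result is
\[
\Big(c_0-\frac C{b^2}\Big)\|w\varphi\|^2\|w\psi\|^2\le2\sum_ze^{-2|z|/b}\Var\langle\theta_z\varphi,M_m\psi\rangle .
\]
For $b$ large this implies \eqref{keyvar}, because $w(0)=1$.
\end{proof}

\subsection{Concatenation}

We draw two consequences, which correspond to the two sides of $p^*$. Set $V_s(\psi)\coloneqq\sum_x|\psi(x)|^{2s}$.

\begin{lemma}\label{growth}
If $s>p^*$, there exists $n_0$ such that $\bbE[V_s(M_{n_0}\psi)]\ge4V_s(\psi)$ for all $\psi$.
\end{lemma}

\begin{proof}
Since $\gamma(s)>0$ and $N_n$ is a sum of at most $(2Rn+1)^d$ terms, we can find $n$ and $y_0$ with $c_1^s\,\bbE|M_n(y_0,0)|^{2s}\ge4$. Take $H=M_n(y_0,\cdot)$, sampled independently of $M_m$. By stationarity, \eqref{key} gives
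\[
\sum_z\pi(z)\,\bbE|(M_{n+m}\psi)(x+z+y_0)|^{2s}\ge4|\psi(x)|^{2s}.
\]
Summing over $x$ proves the claim with $n_0=n+m$.
\end{proof}

\begin{lemma}\label{tail}
If $p\ge1$ and $\gamma(p)=0$, then for all $u>0$
\[
\bbP\Big(\sup_{n,y}|M_n(y,0)|^2>u\Big)\le(c_1u)^{-p}.
\]
In particular, the model is rigid if and only if $p^*=\infty$.
\end{lemma}

\begin{proof}
Fix $N$. Let $E$ be the event that $|M_n(y,0)|^2>u$ for some $n\le N$ and some $y$. On $E$, let $(\tau,\xi)$ be the first such pair in lexicographic order.

Start from a unit vector $\psi_0$ supported at the origin, and set $(t_0,x_0)=(0,0)$. Given $(t_j,x_j)$, draw an independent $z$ with law $\pi$, and look at the environment shifted by $(t_j+m,x_j+z)$. If it does not belong to $E$, we stop. Otherwise the step is a success, and we set $(t_{j+1},x_{j+1})\coloneqq(t_j+m+\tau,\,x_j+z+\xi)$.

The $t_j$ are stopping times. Given the past up to $t_j$, the shifted environment is therefore a copy of $\omega$, independent of $z$ and of the $m$ intermediate steps. Applying \eqref{key} with $H=M_\tau(\xi,\cdot)$ computed in this copy, we obtain
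\[
\bbE\big[|\psi_{t_{j+1}}(x_{j+1})|^{2p}\ind_{\{\text{success}\}}\mid\text{past}\big]\ge(c_1u)^p\,\bbP(E)\,|\psi_{t_j}(x_j)|^{2p}.
\]
After $k$ steps this gives
\[
\big((c_1u)^p\bbP(E)\big)^k\le\sum_{n\le k(N+m)}\bbE[N_n^p]\le e^{o(k)} .
\]
Hence $\bbP(E)\le(c_1u)^{-p}$, and we let $N\to\infty$.

If $p^*=\infty$, letting $p\to\infty$ shows that $|M_n(y,0)|^2\le1/c_1$ almost surely. Conversely, if the entries are bounded then $N_n\le Cn^d$, so $p^*=\infty$.
\end{proof}

\section{Reduction of the theorems to three propositions}\label{orga}

The first proposition deals with the case where all moments of order $s>1$ grow exponentially.

\begin{proposition}\label{one}
We have $p^*=1$ if and only if there exists $n$ such that
\begin{equation}\label{criterion}
\sum_y\bbE|M_n(y,0)|<1 .
\end{equation}
In that case the model is localized.
\end{proposition}

The second says that controlling a single moment above the first forces delocalization.

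\begin{proposition}\label{two}
If $1<p^*<2$, then alternative \textup{(b)} of Theorem~\ref{sharp} holds.
\end{proposition}

The third is where recurrence enters.

\begin{proposition}\label{three}
If $d\le2$ and $p^*<\infty$, then $\gamma(2)>0$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{low} and~\ref{sharp} and of Corollary~\ref{open}]
If $\gamma(2)>0$ then $p^*<2$, so Theorem~\ref{sharp} follows from Propositions~\ref{one} and~\ref{two}.

Let $d\le2$ and suppose that the model is not rigid. Then (G) holds by Lemma~\ref{second}, $p^*<\infty$ by Lemma~\ref{tail}, and $\gamma(2)>0$ by Proposition~\ref{three}. The interval $[1+\frac2d,2)$ is empty, so alternative (a) holds. This proves Theorem~\ref{low}.

For the corollary, Appendix~\ref{appsecond} shows that $r$ is a simple, isolated and dominant eigenvalue of $\Phi$. It thus depends continuously on the parameter, and \eqref{criterion} is an open condition. At a boundary point we have $p^*>1$, and Theorem~\ref{sharp} applies.
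\end{proof}

\section{Proof of Proposition~\ref{one}}\label{secone}

\subsection{The finite-volume criterion}

Assume that $p^*=1$. We use the strategy of \cite{JL24,JL25}: a rare amplification of logarithmic duration is unlikely to occur under $\bbP$, but is very likely to occur under $W_n\bbP$. In those papers the second claim is proved along a random path. We replace the path by an operator inequality.

Set $\varepsilon\coloneqq1/(6d+4)$ and $s\coloneqq1+\varepsilon$. There are arbitrarily large $T$ with $\bbE[N_T^s]\ge e^{cT}$. Since $N_T\le e^{CT}$, we also have
\[
\bbE[N_T^s]\le1+\sum_{0\le j\le CT}e^{s(j+1)}\,\bbP(N_T\ge e^j).
\]
So some $u=e^j$ satisfies $u^s\bbP(N_T\ge u)\ge e^{cT/2}$. This implies
\begin{equation}\label{seed}
T\le C\log u\qquad\text{and}\qquad\bbE\big[N_T\ind_{\{N_T\ge u\}}\big]\ge u^{-\varepsilon}.
\end{equation}
Let $E_x\coloneqq\{\sum_y|M_T(y,x)|^2\ge u\}$ and
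\[
Y\coloneqq\sum_x\bbE\big[\ind_{E_x}M_T^*P_{B(x,RT)}M_T\big].
\]
This is a nonnegative convolution of finite range. The term $x=0$ shows that $\tr Y\ge u^{-\varepsilon}$. By (S), $\Phi^m(Y)\ge c_0u^{-\varepsilon}I$.

Let $n\coloneqq\lfloor u^{1/(3d+2)}\rfloor$, and let $\psi_0$ be a unit vector supported at the origin. For $t\le n-m-T$, let $\cE_t$ be the event $\bigcup_{|x|\le2Rn}E_x$, shifted in time by $t+m$. The vector $\psi_{t+m+T}$ is supported in $B(0,Rn)$, and each site belongs to $(2RT+1)^d$ of the balls $B(x,RT)$. Therefore
\[
\bbE\big[W_{t+m+T}\ind_{\cE_t}\mid\cF_t\big]\ge cT^{-d}\langle\psi_t,\Phi^m(Y)\psi_t\rangle\ge\kappa W_t,\qquad\kappa\coloneqq c'T^{-d}u^{-\varepsilon}.
\]
Since $W$ is a martingale, it follows that $\bbE[W_{t+m+T}\ind_{\cE_t^c}\mid\cF_t]\le(1-\kappa)W_t$.

Let $\cE$ be the union of the events $\cE_t$ over the multiples $t\le n-m-T$ of $m+T$. We iterate the last bound, and use $u^{-\varepsilon}\ge cn^{-1/2}$ and $T\le C\log n$. For $T$ large, this gives
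\[
\bbE[W_n\ind_{\cE^c}]\le W_0(1-\kappa)^{\lfloor n/(m+T)\rfloor}\le e^{-n^{1/3}} .
\]
On the other hand $\bbE[N_T]\le C$, so Markov's inequality yields $\bbP(\cE)\le Cn^{d+1}/u\le Cn^{-2d-1}$. By the Cauchy--Schwarz inequality,
\[
\bbE\big[\sqrt{W_n}\big]\le\sqrt{W_0\,\bbP(\cE)}+\sqrt{\bbE[W_n\ind_{\cE^c}]}\le Cn^{-d-1/2}.
\]
Applying this to the $q$ basis vectors at the origin, we find $\sum_y\bbE|M_n(y,0)|\le Cn^{-1/2}$. So \eqref{criterion} holds when $T$ is large.

\subsection{Consequences of the criterion}

Assume \eqref{criterion}, and let $\varrho<1$ denote its left-hand side. As in \cite{CV06}, we decompose over the positions at times $n,2n,\dots$. The triangle inequality and independence give
\begin{equation}\label{decay}
\bbE\|\psi_{kn}\|\le\bbE\sum_x|\psi_{kn}(x)|\le\varrho^k\sum_x|\psi_0(x)| .
\end{equation}
Thus $\gamma(1/2)<0$. Since $\gamma$ is convex and $\gamma(1)=0$, we get $p^*=1$.

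The law of $(M_n(y,0))_y$ is the same on all sufficiently large tori as on $\bbZ^d$, so \eqref{decay} holds there too. By the Borel--Cantelli lemma and \eqref{bounded}, there is $\chi>0$, independent of $L$, such that almost surely
\[
\limsup_{t\to\infty}\frac1t\log W_t\le-\chi .
\]
This is the first part of \eqref{localized}.

The second part follows by the argument of \cite{CH02,CSY03}. On $[c,\infty)$ we have $\log x\ge(x-1)-C(x-1)^2$. Lemma~\ref{increments} then gives $\bbE[\log\Lambda_t\mid\cF_t]\ge-C(\varepsilon_L+I_t)$. The variables $\log\Lambda_t$ are bounded, so the law of large numbers for martingales yields
\[
\frac1k\log W_k\ge-C\varepsilon_L-\frac Ck\sum_{t<k}I_t-o(1).
\]
As soon as $C\varepsilon_L\le\chi/2$, we obtain $\liminf_k\frac1k\sum_{t<k}I_t\ge\chi/(2C)$.\qed

\begin{remark}\label{born}
On $\bbZ^d$, let $\widetilde\bbP$ be the law with density $W_n/W_0$ on $\cF_n$. If $p^*=1$, then \eqref{decay} shows that $\widetilde\bbP(W_n\le e^{cn})\le e^{cn/2}\,\bbE[\sqrt{W_n}]/W_0$ is summable for small $c$. Moreover,
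\[
\widetilde\bbE[\log\Lambda_t\mid\cF_t]=\bbE[\Lambda_t\log\Lambda_t\mid\cF_t]\le\Var(\Lambda_t\mid\cF_t)\le CI_t .
\]
Hence the second part of \eqref{localized} also holds $\widetilde\bbP$-almost surely.
\end{remark}

\section{Proof of Proposition~\ref{two}}\label{sectwo}

Write $p=p^*\in(1,2)$ and fix $s\in(p,2]$. Let $n_0$ be given by Lemma~\ref{growth}, and set $U_k\coloneqq V_s(\psi_{kn_0})$. Constants may depend on $\psi_0$, except in Lemma~\ref{peak} and Section~\ref{positive}.

The sequence $U_k$ has a positive drift, while Lemma~\ref{tail} makes it unlikely to become large. We deduce that it is summable. Drift arguments for a functional of the endpoint distribution go back to \cite{CH06} and are used in \cite{JL24}. The functional there is built from the Green function of a random walk, whereas ours is an $\ell^{2s}$ norm.

\subsection{Large values of $U_k$ produce peaks}

\begin{lemma}\label{peak}
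There exists $\delta>0$ such that, for every $\psi_0\neq0$,
\[
\bbP\Big(\sup_{n,x}|\psi_n(x)|^{2s}>\delta V_s(\psi_0)\Big)\ge\frac12 .
\]
\end{lemma}

\begin{proof}
By homogeneity, take $U_0=1$. The terms of $V_s(M_{n_0}\psi)$ have a finite range of dependence, so
\[
\Var V_s(M_{n_0}\psi)\le C\sum_x|\psi(x)|^{4s}\le CV_s(\psi)\sup_x|\psi(x)|^{2s}.
\]
Let $G_k$ be the event that $U_j\ge2U_{j-1}$ for $1\le j\le k$ and $\sup_x|\psi_{kn_0}(x)|^{2s}\le\delta$. By Lemma~\ref{growth} and Chebyshev's inequality, on $G_k$ we have
\[
\bbP(U_{k+1}<2U_k\mid\cF_{kn_0})\le C\delta/U_k\le C\delta2^{-k}.
\]
Take $\delta\le1$. On $\bigcap_kG_k$ we have $\|\psi_{kn_0}\|^2\ge U_k\ge2^k$. This event is null, because the martingale $W$ converges. Hence $\bbP(\sup_{n,x}|\psi_n(x)|^{2s}\le\delta)\le2C\delta$, and we choose $\delta$ small.
\end{proof}

\subsection{The tail of the martingale}

For large $a$, let $S=S_a\coloneqq\inf\{k\colon U_k\ge a^s\}$. We apply Lemma~\ref{peak} at time $Sn_0$, and then Lemma~\ref{tail} at each site of the support of $\psi_0$. This gives
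\begin{equation}\label{Stail}
\bbP(S_a<\infty)\le2\,\bbP\Big(\sup_{n,x}|\psi_n(x)|^2>\delta^{1/s}a\Big)\le Ca^{-p}.
\end{equation}
We have $V_s(\psi_{n+1})\le CV_s(\psi_n)$, so $U_{S\wedge k}\le C\min(\sup_jU_j,a^s)$. Integrating \eqref{Stail} and using $s>p$, we get $\bbE[U_{S\wedge k}]\le Ca^{s-p}$.

By Lemma~\ref{growth}, $U_k-3\sum_{j<k}U_j$ is a submartingale. Optional stopping therefore yields
\begin{equation}\label{sumV}
\bbE\Big[\sum_{n<Sn_0}V_s(\psi_n)\Big]\le C\,\bbE\Big[\sum_{j<S}U_j\Big]\le Ca^{s-p}.
\end{equation}
Since $s\le2$, Lemma~\ref{increments} implies that
\[
\bbE\big[|W_{n+1}-W_n|^s\mid\cF_n\big]\le CV_2(\psi_n)^{s/2}\le CV_s(\psi_n).
\]
The von Bahr--Esseen inequality \cite{BE65} states that $\bbE|\sum_nD_n|^s\le2\sum_n\bbE|D_n|^s$ for martingale differences $D_n$ and $s\in[1,2]$. Together with Doob's inequality, \eqref{Stail} and \eqref{sumV}, it gives
\[
\bbP\Big(\sup_n|W_n-W_0|\ge a\Big)\le\bbP(S_a<\infty)+Ca^{-s}a^{s-p}\le Ca^{-p}.
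\]
This is the announced tail bound. As $p>1$, the variable $\sup_nW_n$ is integrable.

Almost surely $S_a=\infty$ for some integer $a$, so $\sum_nV_s(\psi_n)<\infty$ by \eqref{sumV}. Since $V_2\le V_s^{2/s}$, it follows that $\sum_nI_n<\infty$ on the event $\{\lim_nW_n>0\}$.

\subsection{The lower bound on $p^*$}

Let $B_n\coloneqq B(nv,K\sqrt n)$. We choose $K$ large, and then $a$ so large that $\bbE[\sup_nW_n\ind_{\{S_a<\infty\}}]$ is small. By Lemma~\ref{second}, for $n$ large,
\[
\bbE\big[\|P_{B_n}\psi_n\|^2\ind_{\{S_a=\infty\}}\big]\ge c .
\]
H\"older's and Jensen's inequalities turn this into
\[
\bbE\big[V_s(\psi_n)\ind_{\{S_a=\infty\}}\big]\ge c|B_n|^{1-s}\ge c'n^{-(s-1)d/2}.
\]
The left-hand side is summable by \eqref{sumV}, so $s>1+2/d$. Letting $s\downarrow p$, we obtain $p\ge1+2/d$.

\subsection{Positivity of the limit}\label{positive}

By polarization, $Q(\eta)\coloneqq\lim_n\langle M_n\eta,XM_n\eta\rangle$ almost surely defines a nonnegative Hermitian form on finitely supported vectors. By uniform integrability, $\bbE[Q(\eta)]=\langle\eta,X\eta\rangle$.

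Let $\eta$ be a unit vector supported in a ball of radius $2Rm$. Then $Q(\eta)$ has mean at least $c$, and is dominated by the trace of $Q$ on that ball, which is integrable. Hence $\bbP(Q(\eta)>0)\ge c$, uniformly in such $\eta$.

Now take any $\psi\ne0$. Let $M_m^{(e)}$ be obtained from $M_m$ by resampling column $e$, and set $\eta_e\coloneqq M_m\psi-M_m^{(e)}\psi$. This vector is supported in $B(e,2Rm)$, and $\|\eta_e\|\le C\|P_{B(e,2Rm)}\psi\|$. By the Efron--Stein inequality and (S) with $Y=I$, we have $\sum_e\bbE\|\eta_e\|^2\ge c\|\psi\|^2$. So $\bbP(\eta_e\ne0)\ge c$ for some $e$.

Let $Q'$ be the copy of $Q$ built from the environment after time $m$. If $Q'(\eta_e)>0$, then $Q'(M_m\psi)$ or $Q'(M_m^{(e)}\psi)$ is positive. Both variables have the law of $Q(\psi)$. Therefore $\bbP(Q(\psi)>0)\ge c$, uniformly in $\psi\neq0$. Since $\psi_n$ never vanishes, $\bbP(\lim_tW_t>0\mid\cF_n)\ge c$ for all $n$. L\'evy's $0$--$1$ law shows that the limit is almost surely positive.\qed

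\section{Proof of Proposition~\ref{three}}\label{secthree}

We prove a renewal inequality for $\bbE[V_2(\psi_n)]$ with kernel $cj^{-d/2}$, which is not summable when $d\le2$. The point is to show that every peak of $\psi$ generates variance, in spite of interference.

Since $p^*<\infty$, there are $c_2>0$ and arbitrarily large $T$ such that
\begin{equation}\label{amplifier}
\bbP\big(|M_T(y_0,0)|\ge e^{c_2T}\big)>0\quad\text{for some }y_0\in B(0,RT).
\end{equation}
We fix a large $T$ with this property and set $n_1\coloneqq T+m$. Constants which depend on $T$ are denoted by $c_T$. Call a site $x$ \textit{dominant} for $\psi$ if $\psi(x)\ne0$ and
\[
|\psi(y)|\le e^{|y-x|/T}|\psi(x)|\quad\text{for all }y .
\]
Let $\cG_x$ be generated by the variables $\omega_{t,z}$ with $t\le n_1$ and $z\in B(x,6RT)$. By Lemma~\ref{second}, we can fix $K$, independent of $T$, such that
\begin{equation}\label{Zlower}
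Z_{k,x}\coloneqq\Phi^k\big(P_{B(x+kv,K\sqrt k)}\big)\quad\text{satisfies}\quad\langle\eta,Z_{k,x}\eta\rangle\ge c\|\eta\|^2
\end{equation}
whenever $\sqrt k\ge8RT$ and $\eta$ is supported in $B(x,8RT)$.

\subsection{The variance generated by a dominant site}

\begin{lemma}\label{observe}
If $x$ is dominant for $\psi$ and $\sqrt k\ge8RT$, then
\[
\Var\Big(\bbE\big[\langle M_{n_1}\psi,Z_{k,x}M_{n_1}\psi\rangle\mid\cG_x\big]\Big)\ge c_T|\psi(x)|^4 .
\]
\end{lemma}

\begin{proof}
We may assume that $x=0$ and $|\psi(0)|=1$. Write $Z=Z_{k,0}$ and $\psi'\coloneqq M_{n_1}\psi$. We first show that there is a deterministic $y_*\in B(0,4RT)$, depending on $\psi$, such that
\begin{equation}\label{amplified}
\bbP\big(|\psi'(y_*)|\ge e^{c_2T/2}\big)\ge c_T .
\end{equation}
Let $H\coloneqq M_T(y_0,\cdot)$, sampled independently of $M_m$. Condition on $H$, and suppose that $H_*\coloneqq\max_y|H(y)|\ge e^{c_2T}$. By \eqref{amplifier}, this has probability at least $c_T$. Let the maximum be attained at $y_1\in B(0,2RT)$, and set
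\[
\Xi_z\coloneqq\sum_yH(y)\,(M_m\psi)(z-y_1+y).
\]
Lemma~\ref{nocancel}, applied to $H(y_1+\cdot)$, gives $\sum_z\pi(z)\bbE|\Xi_z|^2\ge c_1H_*^2$. Since the origin is dominant, we also have $|\Xi_z|\le CT^dH_*e^{|z|/T}$.

For $T$ large, the terms with $|z|>T$ thus contribute less than $c_1H_*^2/2$. So some $z\in B(0,T)$ satisfies $\bbE|\Xi_z|^2\ge c_1H_*^2/2$, and hence $\bbP(|\Xi_z|^2\ge c_1H_*^2/4)\ge cT^{-2d}$. The shift $z-y_1$ depends on $H$, but it lies in $B(0,3RT)$. By the pigeonhole principle, one deterministic shift $z_*$ in this ball works with probability at least $c_T$. By stationarity, \eqref{amplified} holds with $y_*=y_0+z_*$.

\smallskip

Let $\psi''$ be obtained from $\psi'$ by resampling the variables that generate $\cG_0$, and set $\eta\coloneqq\psi'-\psi''$. Then $\psi'(y_*)$ is $\cG_0$-measurable, $\psi''$ is independent of $\cG_0$, and $\eta$ is supported in $B\coloneqq B(0,8RT)$. Write $\Gamma\coloneqq\langle\psi',Z\psi'\rangle$. By \eqref{Zlower},
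\begin{equation}\label{excess}
\begin{split}
\bbE[\Gamma\mid\cG_0]-\bbE[\Gamma]&=\bbE\big[\langle\eta,Z\eta\rangle+2\operatorname{Re}\langle\eta,Z\psi''\rangle\mid\cG_0\big]\\
&\ge c\,\bbE\big[\|\eta\|^2\mid\cG_0\big]-C\,\bbE\|P_BZ\psi''\|^2 .
\end{split}
\end{equation}
Lemma~\ref{second}(i) and dominance give
\[
\bbE|\psi''(y)|^2\le C\|P_{B(y,Rn_1)}\psi\|^2\le CT^de^{2|y|/T}.
\]
By Lemma~\ref{second}(ii), the same bound holds for $\bbE|(Z\psi'')(y)|^2$ when $T$ is large. The last term in \eqref{excess} is therefore at most $CT^{2d}$. Finally, $\|\eta\|^2\ge\frac12|\psi'(y_*)|^2-|\psi''(y_*)|^2$, so
\[
\bbE[\Gamma\mid\cG_0]-\bbE[\Gamma]\ge c|\psi'(y_*)|^2-CT^{2d}.
\]
On the event in \eqref{amplified}, the right-hand side exceeds one for $T$ large. This proves the lemma.
\end{proof}

\subsection{The renewal inequality}

Let $\psi\ne0$. For any site $y$, a maximizer of $x\mapsto|\psi(x)|e^{-|x-y|/T}$ is dominant, and it satisfies $|\psi(y)|\le|\psi(x)|e^{-|x-y|/T}$. So dominant sites carry a fraction at least $c_T$ of $V_2(\psi)$. Keeping one residue class modulo $12RT+1$, we find a set $\mathcal X$ of dominant sites such that the $\cG_x$, $x\in\mathcal X$, are independent and $\sum_{x\in\mathcal X}|\psi(x)|^4\ge c_TV_2(\psi)$.

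Set $\Gamma_y\coloneqq\langle M_{n_1}\psi,\Phi^k(P_{\{y\}})M_{n_1}\psi\rangle$. By independence, $\Var\Gamma_y\ge\sum_{x\in\mathcal X}\Var\bbE[\Gamma_y\mid\cG_x]$. For each $x$, we sum over $y\in B(x+kv,K\sqrt k)$ and apply the Cauchy--Schwarz inequality and Lemma~\ref{observe}. For $\sqrt k\ge8RT$, this gives
\begin{equation}\label{onestep}
\sum_y\Var\Gamma_y\ge c\,k^{-d/2}\sum_{x\in\mathcal X}\Var\bbE\big[\langle M_{n_1}\psi,Z_{k,x}M_{n_1}\psi\rangle\mid\cG_x\big]\ge c_Tk^{-d/2}V_2(\psi).
\end{equation}

Let $\psi_0$ be a unit vector supported at the origin, and set $a_N\coloneqq\bbE[V_2(\psi_{Nn_1})]>0$. For each $y$, decompose $|\psi_{Nn_1}(y)|^2$ into martingale increments along the multiples of $n_1$. Given $\cF_{(N-j)n_1}$, the next increment has variance $\Var\Gamma_y$, with $\psi=\psi_{(N-j)n_1}$ and $k=(j-1)n_1$. By orthogonality and \eqref{onestep}, there is $j_0$ such that
\[
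a_N\ge c_T\sum_{j=j_0}^Nj^{-d/2}a_{N-j}\qquad\text{for all }N\ge j_0 .
\]
Since $d\le2$, we can choose $J$ with $c_T\sum_{j=j_0}^Jj^{-d/2}\ge2$. Then $a_N\ge2\min(a_{N-1},\dots,a_{N-J})$ for $N\ge J$, so $a_N$ grows exponentially. As $V_2(\psi_n)\le N_n^2$, we conclude that $\gamma(2)>0$.\qed

\appendix

\section{Proof of Lemma~\ref{second}}\label{appsecond}

Set $\Phi_1\coloneqq\Phi-\Phi_0$, so that $\Phi_1(Y)=\bbE[(A_1-\bar A)^*Y(A_1-\bar A)]$. For every bounded $Y$, the operator $\Phi_1(Y)$ has range $2R$ and depends only on the blocks $Y(x,y)$ with $|x-y|\le4R$. In particular, $\Phi_1$ has finite rank on $\cS$.

\subsection{Condition (G) for $d\le2$}

Suppose that $\bar r=r=1$. Let $\rho(k)$ be the spectral radius of the symbol $\bar A(k)$. Its maximum is $1$, attained at some $k_0$.

Consider the eigenvalues of modulus one of $\bar A(k_0)$, with multiplicity, and let $\Pi(k)$ be the product of their continuations. The function $\Pi$ is smooth near $k_0$, and $|\Pi|$ has a maximum there. Hence $\rho(k)\ge1-C|k-k_0|^2$ near $k_0$. With $\mathrm dk$ the normalized Lebesgue measure, we get for $n\ge1$
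\[
t_n\coloneqq\tr\Phi_0^{mn}(I)\ge\int\rho(k)^{2mn}\,\mathrm dk\ge cn^{-d/2}.
\]
Let $u_n\coloneqq\tr\Phi^{mn}(I)>0$. We have the identity
\[
\Phi^{mn}=\Phi_0^{mn}+\sum_{j<n}\Phi_0^{m(n-1-j)}(\Phi^m-\Phi_0^m)\Phi^{mj}.
\]
With (S), it gives $u_n\ge c_0\sum_{j<n}t_{n-1-j}u_j$. Since $\sum_nt_n=\infty$, the sequence $u_n$ grows exponentially. This contradicts $r=1$.

\subsection{The eigenvector}

Assume (G). The map $\Phi$ preserves the cone of nonnegative elements of $\cS$. Its spectral radius on $\cS$ is $r=1$, and its essential spectral radius is at most $\bar r<1$.

We use the following form of the Krein--Rutman theorem \cite{N81}. If a bounded linear map preserves a total closed cone, and its essential spectral radius is smaller than its spectral radius, then the spectral radius is an eigenvalue with an eigenvector in the cone. This provides a nonzero $X\ge0$ with $\Phi(X)=X$. By (S), $X\ge c_0(\tr X)I$, which proves (i).

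Let $Y\in\cS$ satisfy $\alpha X\le Y\le\beta X$. Applying (S) to $Y-\alpha X$ and to $\beta X-Y$, we find $\alpha'X\le\Phi^m(Y)\le\beta'X$, with $[\alpha',\beta']\subset[\alpha,\beta]$ and $\beta'-\alpha'\le(1-c)(\beta-\alpha)$. So $\Phi^n$ converges exponentially fast on $\cS$ to a projection onto $\bbR X$. In particular, $1$ is a simple, isolated and dominant eigenvalue.

\subsection{Decay and diffusive confinement}

For (ii), we write
\[
\Phi^k(P_B)=\Phi_0^k(P_B)+\sum_{j<k}\Phi_0^j\Phi_1\Phi^{k-1-j}(P_B).
\]
By (i), $\|\Phi^i(P_B)\|\le C$ for all $i$. By (G), the $j$-th term has norm at most $Ce^{-cj}$, and its range is at most $2R(j+1)$. The first term obeys the same bounds with $j=k$. This proves (ii) for $\Phi^k(P_B)$. The case of $X$ follows, because $X$ is a multiple of $\lim_k\Phi^k(I)$.

For (iii), let $\Phi_\zeta$ be the map associated with the kernel $e^{\zeta\cdot(x-y)}A_1(x,y)$, where $\zeta\in\bbR^d$. It depends smoothly on $\zeta$. By perturbation theory, for small $\zeta$ it has a simple dominant eigenvalue $\lambda(\zeta)=\exp(2v\cdot\zeta+O(|\zeta|^2))$ for some $v\in\bbR^d$, and $\|\Phi_\zeta^n(I)\|\le C\lambda(\zeta)^n$. In other words,
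\[
\bbE\sum_xe^{2\zeta\cdot(x-nv)}|(M_n\psi)(x)|^2\le Ce^{Cn|\zeta|^2}\sum_xe^{2\zeta\cdot x}|\psi(x)|^2 .
\]
Taking $\zeta=\pm e_i/\sqrt n$ for $1\le i\le d$ gives (iii).\qed

\section{Proof of Proposition~\ref{check}}\label{appex}

We identify convolutions with their symbols, and write $\sigma^2>0$ for the variance of the random variable in each model. We do not normalize $r$, unless we say so.

In each model, the entries of $M_n$ are continuous functions of finitely many variables. So the model is not rigid if $r^{-n/2}\|M_n\|$ can grow exponentially for environments with values in the support of the law. By Theorem~\ref{low}, for $d\le2$ it suffices to check this property and (S).

\subsection{Model (1)}

We have $\Phi_1(Y)=\sigma^2\int|D|^2Y$, so (S) holds with $m=1$. If $\bbE[a]=0$, then $\bar r=0$ and (G) holds. Let $a_*$ be a point of maximal modulus in the support of $a$. Then
\[
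r\le\|\Phi(I)\|=|\bbE[a]|^2\max|D|^2+\sigma^2\int|D|^2\le|a_*|^2\max|D|^2 .
\]
The last inequality is strict unless $|a|$ and $|D|$ are both constant, in which case $A_n$ is a deterministic multiple of a unitary operator. In the constant environment $a\equiv a_*$, we have $\|M_n\|=(|a_*|\max|D|)^n$. So the model is not rigid in all other cases.

\subsection{Model (2)}

Absorb $\bbE[V]$ into $h$, and let $E_{11}\coloneqq\operatorname{diag}(1,0)$. Then
\[
\bar A(k)=\begin{pmatrix}h(k)&-1\\1&0\end{pmatrix},\qquad\Phi_1(Y)=\sigma^2\Big(\int Y_{11}\Big)E_{11}.
\]
For $Y\ge0$, set $y_j\coloneqq\int(\Phi^jY)_{11}$. Since $h$ is bounded, we have $E_{11}+\Phi_0(E_{11})\ge cI$ and $\int\big(Y_{11}+(\Phi_0Y)_{11}\big)\ge c\tr Y$. Therefore
\[
y_1=\int(\Phi_0Y)_{11}+\sigma^2y_0\ge c\tr Y,\qquad y_2\ge\sigma^2y_1 .
\]
It follows that $(\Phi^3-\Phi_0^3)(Y)\ge\sigma^2\big(y_2E_{11}+y_1\Phi_0(E_{11})\big)\ge c(\tr Y)I$. This is (S) with $m=3$.

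Let $d\le2$, and normalize so that $r=1$. Suppose that the support of $V$ has at least three points. Let $V'$ have the same mean as $V$ and be carried by the two extreme points of this support. Its variance is strictly larger, so the associated map satisfies $\Phi'\ge\Phi$ on nonnegative operators and $\Phi'(X)\ge X+cE_{11}$. By (S),
\[
(\Phi')^4(X)\ge\Phi^3(X+cE_{11})\ge(1+c')X .
\]
So $\|M_n\|$ grows exponentially for some environments in the support, and the model is not rigid.

\subsection{Model (3)}

Here $\Phi(I)=I$, so $r=1$. Since $\bar r=\bbE[a]^2<1$, condition (G) holds in every dimension. The operator $\Phi_1(Y)$ is $\sigma^2$ times the diagonal part of $\int U^*YU$. On constant diagonal symbols, $\Phi_1$ acts by the transpose of the primitive matrix in Section~\ref{examples}, multiplied by $\sigma^2$. For $m$ large and $Y\ge0$, we thus have
\[
(\Phi^m-\Phi_0^m)(Y)\ge\Phi_1^m(Y)\ge c(\tr Y)I .
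\]
Finally, the largest point $a_*$ of the support of $a$ exceeds one, and $\|M_n\|=a_*^n$ when $a\equiv a_*$. The model is not rigid.\qed

\end{document}
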